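\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ub}{\underline{u}}
\newcommand{\Db}{\underline{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Smooth interior perturbations to naked singularities]{Smooth interior perturbations to naked singularities of a scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christodoulou's $k$-self-similar naked singularities are known to be unstable to trapped surface formation under perturbations that are small below the H\"older exponent $\frac{k^2}{1-k^2}$. For small $k$ we prove instability in $C^\infty$. We add to the scalar field an arbitrarily small multiple of a fixed smooth bump function supported in the interior. One sign of the multiple produces a trapped surface, and the other removes the singularity. The trapped surface survives small gravitational perturbations without symmetry. The cause is a smooth mode growing at the rate $2k^2+O(k^4)$. These results contradict the stability theorem stated in recent preprints of Singh and Zheng.
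\end{abstract}

\maketitle

\section{Introduction}

\subsection{Previous results}

The weak cosmic censorship conjecture predicts that naked singularities are exceptional in gravitational collapse. It is best understood for the spherically symmetric Einstein--scalar field equations
\begin{equation}\label{ES}
\mathbf{Ric}_{\alpha\beta}=2\partial_\alpha\phi\,\partial_\beta\phi,\qquad \Box_g\phi=0 .
\end{equation}
For this system Christodoulou constructed $k$-self-similar naked singularities for $0<k^2<\frac13$ \cite{Chr94}, and proved that naked singularities are non-generic in the class BV \cite{Chr99}. His instability is driven by the divergence of the blue-shift integral
\begin{equation}\label{blue}
\int_\N\frac{\mu}{1-\mu}\frac{\mathrm{d}r}{r},\qquad \mu=\frac{2m}{r},
\end{equation}
on the past null cone $\N$ of the singularity. The mechanism was extended to gravitational perturbations by Li--Liu \cite{LiLiu} and An \cite{An}. All these perturbations are exterior: they leave the past of $\N$ unchanged.

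Let $C_o$ be the initial outgoing cone of a $k$-self-similar solution and let $S_0=C_o\cap\N$. The data $\partial_r(r\phi)$ are smooth away from $S_0$. At $S_0$ they have the H\"older exponent
\[
\gamma=\frac{k^2}{1-k^2},
\]
which is called the threshold. J.~Li \cite{Li25} produced trapped surfaces by interior perturbations, supported before $S_0$, that are small in any given $C^\alpha$ with $\alpha<\gamma$. J.~Li and T.~Li then treated gravitational perturbations.

\begin{theorem}[\cite{LL26}]\label{thm:LL}
Trapped surfaces arise from a family of perturbations of the shear of $C_o$ that is supported before $S_0$, is bounded in $C^\gamma_{\ub}$, and tends to zero in $C^\alpha_{\ub}C^\infty_\vartheta$ for all $\alpha<\gamma$. They also arise from a family that concentrates at a point of $S_0$ and tends to zero in $H^{\frac12+\alpha}(C_o)$ for all $\alpha<\gamma$.
\end{theorem}

None of these families tends to zero at the threshold, and this has been regarded as sharp. Singh \cite{JS2} proved stability at and above the threshold for the linear wave equation on the fixed background. The preprints of Singh--Zheng \cite{SZ26} and Zheng \cite{Zheng} state linearized and nonlinear stability for \eqref{ES} when $k^2\ll1$. Whether some small perturbation removes the singularity is asked in \cite{Li25,LL26,Zheng}.

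Recently Cicortas--Rodnianski \cite{CR} constructed, in $2+1$ dimensions with negative cosmological constant, locally naked singularities that separate collapse from non-collapse. They note that the examples of \cite{Chr94} are not believed to have this property.

\subsection{The main results}

We take $k>0$ and scale the solution so that $r=1$ on $S_0$. Let $\phi_k(r)$ be its scalar field on $C_o$. Spherically symmetric data are prescribed by giving $\phi$ as a function of $r$. In a perturbed solution, $\N$ denotes the incoming cone from $S_0$. We distinguish two outcomes.
\begin{itemize}
\item \emph{Collapse}: the maximal development contains a trapped sphere strictly before $\N$.
\item \emph{Regularization}: no sphere on or before $\N$ is trapped, $\mu\to0$ uniformly as the vertex of $\N$ is approached from the past, the integral \eqref{blue} is finite, and the solution continues as a BV solution to a neighborhood of that vertex.
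\end{itemize}
In the second case the vertex is a regular point in the sense of \cite{Chr93,Chr99}. The solution is not smooth there, because the data are not smooth at $S_0$.

\begin{theorem}\label{main1}
Let $F\in C_c^\infty((0,1))$ satisfy
\[
I(F):=\int_0^1\frac{rF(r)}{1-r}\dd r>0 .
\]
There is $k_F>0$ such that for each $0<k\le k_F$ and all sufficiently small $|\epsilon|$, the data $\phi_k+\epsilon F$ lead to collapse if $\epsilon>0$ and to regularization if $\epsilon<0$. The radius of the trapped sphere tends to zero as $\epsilon\searrow0$.
\end{theorem}

Any non-negative bump function is admissible. The perturbations have a fixed support before $S_0$ and tend to zero in $C^\infty(C_o)$. They are therefore small in every H\"older and Sobolev norm, including those at and above the threshold. The solution is also critical with respect to its own amplitude.

\begin{theorem}\label{main2}
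There is $k_0>0$ such that for $0<k\le k_0$ the data $\kappa\phi_k$ lead to collapse if $1<\kappa\le2$ and to regularization if $0<\kappa<1$.
\end{theorem}

Outside spherical symmetry, the free data on $C_o$ are $\phi$ and the conformal metric of the sections, whose derivative gives the shear.

\begin{theorem}\label{main3}
Let $F$, $k$ and $\epsilon>0$ be as in Theorem \ref{main1}. Fix a compact shell in $C_o\cap\{0<r<1\}$ containing the support of $F$. A closed trapped surface still forms after any further perturbation of the free data that is supported in this shell and is sufficiently small in $C^\infty$. In particular, trapped surfaces arise from a family of perturbations with non-zero shear and no symmetry, supported before $S_0$, that tends to zero in $C^\infty(C_o)$.
\end{theorem}

\begin{remark}
Compared with Theorem \ref{thm:LL} and \cite{Li25}, the exponent $\alpha<\gamma$ is replaced by $\alpha=\infty$. There are two restrictions: $k$ is small, and the scalar field is perturbed. For larger $k$, or for perturbations of the shear alone, we do not improve Theorem \ref{thm:LL}. Also, regularization is a statement near the vertex. We do not prove global dispersion, which depends on the exterior data.
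\end{remark}

\begin{remark}
Theorems \ref{main1} and \ref{main2} are incompatible with the stability statement of \cite{SZ26,Zheng}. Both kinds of perturbation are small in the norm used there, and \cite{Zheng} explicitly asserts stability for $\kappa\phi_k$ with $\kappa$ near $1$. We have compared the statements only, and have not located the step at which the two analyses differ. The conflict appears already in Section \ref{sec:mode}, whose estimates are elementary. The results of \cite{JS2} on exterior perturbations and on the fixed-background wave equation are not affected.
\end{remark}

\subsection{Main ideas of the proof}

\subsubsection{The feedback of the blue shift}
Earlier instability proofs use the blue shift of the background to amplify a rough perturbation. Here a smooth perturbation changes the blue shift, which then amplifies the rough part of the background.

Let $t=-\log r$ on $\N$. Let $A(t)$ be the scale-invariant coefficient of the H\"older singularity along $\N$, normalized so that $A\approx1$ for the background. With $q_\N=\frac{\mu}{1-\mu}\big|_\N$, it obeys the exact law
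\[
\frac{\mathrm{d}A}{\mathrm{d}t}=\frac{q_\N-k^2}{1-k^2}\,A .
\]
The background has $q_\N=k^2$, so the blue shift exactly balances the loss caused by the shrinking scale.

In self-similar coordinates, incoming rays peel away from $\N$ and fill the interior. After a bounded time the whole interior profile is therefore close to $A$ times the background profile. Since mass is quadratic in the field, $q_\N\approx k^2A^2$, and
\[
\frac{\mathrm{d}A}{\mathrm{d}t}\approx k^2A(A^2-1).
\]
The equilibrium $A=1$ is unstable, with rate $2k^2$. This effect is absent when the metric is held fixed. We justify the reduction by an invariant cone argument, valid until $A$ reaches a large absolute constant.

\subsubsection{From growth to trapping}
At that amplitude the solution still has $\mu=O(k^2)$. Nevertheless, a shell of relative width $e^{-1/\gamma}$ near $\N$ satisfies Christodoulou's trapped surface criterion \cite{Chr91}.

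It remains to exclude a new naked singularity that would end the development before the trapped sphere appears. We find two convexity inequalities which hold for our data and are preserved by the full nonlinear evolution. They force the center to stay regular as long as nothing is trapped.

\section{Equations}

We write $g=-4\Omega^2\,\mathrm{d}u\,\mathrm{d}\ub+r^2g_{S^2}$. The coordinates are fixed by $C_o=\{u=0\}$, by $\ub=r$ on $C_o$, and by $u=\ub$ at the center. Thus $\N=\{\ub=1\}$. The outgoing cones are denoted by $C_u$. Put $\lambda=\partial_{\ub}r$ and $\nu=\partial_ur$. Then $1-\mu=-\Omega^{-2}\lambda\nu$ and
\begin{equation}\label{rr}
\partial_u(r\lambda)=\partial_{\ub}(r\nu)=-\Omega^2 .
\end{equation}
Hence $\nu<0$ everywhere, and a sphere is trapped exactly when $\lambda<0$.

Where $\lambda>0$, define
\[
D=\frac r\lambda\partial_{\ub},\qquad \Db=-\frac r\nu\partial_u,\qquad \theta=D\phi,\qquad \xi=\Db\phi,\qquad q=\frac{\mu}{1-\mu}\ge0 .
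\]
Note that $D=r\partial_r$ along $C_u$, and that $\Db r=-r$. The standard equations (see \cite{Chr93,LO}) become
\begin{align}
\Db\log\lambda&=-q, & D\log|\nu|&=q,\label{e1}\\
\Db\theta&=q\theta-\xi, & D\xi&=\theta-q\xi,\label{e2}\\
\Db q&=(1+q)(q-\xi^2), & Dq&=(1+q)(\theta^2-q).\label{e3}
\end{align}
The last equation is equivalent to $2\partial_rm=(1-\mu)\theta^2$. By \eqref{e1},
\begin{equation}\label{comm}
[\Db,D]=(q-1)(D+\Db).
\end{equation}
Let $P=D\theta+\theta=r\partial_r^2(r\phi)$. Since $P=D(\phi+\theta)$ and $\Db(\phi+\theta)=q\theta$, commuting gives
\begin{equation}\label{eP}
\Db P=(2q-1)P+\theta\big[(1+q)\theta^2-3q\big].
\end{equation}

We use the following known facts.
\begin{enumerate}
\item[(F1)] \cite{Chr93} Data with $\partial_r(r\phi)$ of bounded variation have a unique maximal BV development. It is global if the total variation is below an absolute constant. Regularity of the data persists. For our data, the solution is smooth in $\{\ub<1\}$ and $\theta,\xi,q$ are continuous up to $\N$.
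\item[(F2)] \cite{Chr93,D} The solution extends across a point of the center if $\mu$ is below an absolute constant in a past neighborhood of that point. It extends across a point off the center if, in a past neighborhood, $\lambda>0$ and $r$ is bounded below.
\item[(F3)] \cite{Chr91}, reproved in \cite{AL}. There are absolute constants $\delta_1,c_1>0$ with the following property. Suppose two spheres on $C_u$, with radii $r_1<r_2$ and masses $m_1,m_2$, satisfy
\[
\delta:=\frac{r_2}{r_1}-1\le\delta_1,\qquad \frac{2(m_2-m_1)}{r_2}>c_1\delta\log\frac1\delta .
\]
Then the solution cannot stay regular with $\lambda>0$, between the incoming cones through these spheres, until the inner cone reaches the center.
\item[(F4)] \cite{Chr94} The $k$-self-similar solution is smooth with $\lambda>0$ in $\{\ub<1\}$, and $\lambda>0$ on $\N$. Its data $\partial_r(r\phi)$ are absolutely continuous. It has a homothetic vector field $S$, tangent to $\N$, with $Sr=r$ and $S\phi=-k$.
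\end{enumerate}

Fix once and for all a number $A_*\ge3$ with $A_*^2>32c_1$, and put $M=A_*+4$. Unless stated otherwise, the constants in $\lesssim$ and $O(\cdot)$ depend only on $M$, and $k$ is small in terms of $M$.

\section{The profile equation and basic lemmas}

Let $R(u)=r(u,1)$ be the radius on $\N$. In $\{\ub\le1\}$ define
\[
t=-\log R,\qquad \sigma=\frac rR,\qquad z=1-\sigma,\qquad n=\frac{\nu}{\nu|_\N},\qquad L=1+\log\frac1z .
\]
A prime denotes $\partial_\sigma$, and $\|\cdot\|$ is the supremum norm in $\sigma\in[0,1]$. In these coordinates
\begin{equation}\label{DDb}
D=\sigma\partial_\sigma,\qquad \Db=\frac\sigma n\big[\partial_t-(n-\sigma)\partial_\sigma\big].
\end{equation}
By \eqref{e1} and \eqref{e3}, we have $q=\sigma n'/n$ and $D\log(\sigma n)'=\theta^2$. So $n$ is determined by $\theta$, as in the Bondi formulation of \cite{Chr86}:
\begin{equation}\label{ndef}
n=\frac{h}{h(1)},\qquad h=\frac1\sigma\int_0^\sigma\Theta\dd s,\qquad \Theta=\exp\int_0^\sigma\frac{\theta^2}{s}\dd s,\qquad q_\N=n'(1).
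\end{equation}

Our unknown is the \emph{profile} $w$, defined by
\begin{equation}\label{wdef}
P=k\sigma z^{\gamma-1}w,\qquad\text{equivalently}\qquad \theta=\frac k\sigma\int_0^\sigma s(1-s)^{\gamma-1}w(s)\dd s .
\end{equation}
This implies $|\theta|\le k\|w\|\sigma L$. From \eqref{e3} we get $\sigma^2n''-\sigma n'=n[(1+q)\theta^2-3q]$. Therefore \eqref{eP} becomes
\begin{equation}\label{ew}
\partial_tw-zVw'=aw+f,
\end{equation}
where
\[
V=\frac{n-\sigma}{z}=1-\frac1z\int_\sigma^1n'\dd s,\qquad a=2n'-1+(1-\gamma)V,\qquad f=\frac{z^{1-\gamma}}{k}\,\theta\Big(n''-\frac{n'}\sigma\Big).
\]
The characteristics $\dot z=zV$ are the incoming cones. At $\sigma=1$,
\begin{equation}\label{a1}
a(1)=(1+\gamma)q_\N-\gamma=\frac{q_\N-k^2}{1-k^2}.
\end{equation}

\begin{lemma}\label{lem:coef}
Suppose $|\theta_1|,|\theta_2|\le Mk\sigma L$ and $|\theta_1-\theta_2|\le\rho k\sigma L$. Let $[\,\cdot\,]$ denote the difference between the values of a quantity for $\theta_1$ and for $\theta_2$. Then
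\begin{gather*}
\|[V]\|+\|[a]\|+\|z^{-\frac12}[a-a(1)]\|+\|z^{-\frac12}[f]\|\lesssim k^2\rho,\\
\Big|\Big[q_\N-\int_0^1\theta^2\dd\sigma\Big]\Big|\lesssim k^4\rho .
\end{gather*}
For $\theta=0$ we have $V=1$, $a=-\gamma$ and $f=0$. Hence, for each $\theta_i$,
\[
|V-1|+|a|\lesssim k^2,\qquad |a-a(1)|+|f|\lesssim k^2z^{\frac12}.
\]
\end{lemma}

\begin{proof}
We have $\theta_i^2\lesssim k^2\sigma^2L^2$ and $|[\theta^2]|\lesssim k^2\rho\sigma^2L^2$. So $\Theta$ and $h$ equal $1+O(k^2)$, and $\|[\Theta]\|+\|[h]\|\lesssim k^2\rho$. Differentiating \eqref{ndef} gives
\[
h'=\frac1{\sigma^2}\int_0^\sigma\Theta\theta^2\dd s,\qquad h''=\frac{\Theta\theta^2}{\sigma^2}-\frac{2h'}{\sigma}.
\]
Hence $|[n']|\lesssim k^2\rho\sigma$ and $|[n'']|\lesssim k^2\rho L^2$. The same bounds without $\rho$ hold for $n'$ and $n''$ themselves. It follows that
\[
\|[V]\|+\|[a]\|\lesssim k^2\rho,\qquad |[a-a(1)]|\lesssim k^2\rho zL^2,\qquad |[f]|\lesssim k^2\rho z^{1-\gamma}L^3 .
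\]
For $\gamma\le\frac14$ the last two weights are $O(z^{1/2})$. The estimate for $q_\N$ follows from
\[
q_\N-\int_0^1\theta^2\dd\sigma=\int_0^1\Big(\frac{\Theta}{h(1)}-1\Big)\theta^2\dd\sigma .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:back}
The $k$-self-similar solution has $q_\N=k^2$. Its profile $w_k$ is independent of $t$ and satisfies
\[
\|w_k-1\|\lesssim k^2,\qquad |w_k'|\lesssim k^2z^{-\frac12}.
\]
\end{lemma}

\begin{proof}
By (F4), $\phi-kt$ and $q$ depend only on $\sigma$. Put $b=\sigma/n$. Then \eqref{DDb} gives
\[
\xi=bk-(1-b)\theta,\qquad \Db\theta=(b-1)D\theta,\qquad \Db q=(b-1)Dq .
\]
Substituting these into \eqref{e2} and \eqref{e3}, we obtain
\begin{equation}\label{ss}
q=k^2-(1-b)(k+\theta)^2,\qquad (1-b)(D\theta+\theta)=bk-q\theta .
\end{equation}
Since $b(1)=1$, we have $q_\N=k^2$. Moreover $Db=(1-q)b$, and $q\le k^2$ wherever $b\le1$. A continuity argument starting at $\sigma=1$ gives $b\le\sigma^{1-k^2}\le\sigma^{1/2}$. In particular $1-b\ge z/2$.

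The second equation in \eqref{ss} is linear in $\theta$ with positive forcing. So $\theta\ge0$, and then
\[
\theta'\le\frac{2kb}{\sigma z}.
\]
Using $b\le\sigma^{1/2}$ we get $\theta\lesssim k\sigma^{1/2}L$, and so $n=1+O(k^2)$ by \eqref{ndef}. Thus $b\le2\sigma$, which improves the bound to $\theta\le4k\log\frac1z\le4k\sigma L$.

Lemma \ref{lem:coef} now applies, and $a(1)=0$ by \eqref{a1}. The stationary form of \eqref{ew} gives $|w_k'|\lesssim k^2z^{-1/2}(1+|w_k|)$. Finally, \eqref{ss} gives $w_k(0)=1/n(0)=1+O(k^2)$, and Gronwall's inequality completes the proof.
\end{proof}

The data in Theorems \ref{main1} and \ref{main2} therefore satisfy $|w(0,\sigma)-w(0,1)|\le Cz^{1/2}$. Consider a compact time interval on which the solution exists up to $\N$ with $\lambda>0$. There $\theta/\sigma$ is bounded, so the last two bounds of Lemma \ref{lem:coef} hold with some finite constant. Integrating \eqref{ew} along characteristics shows that $w$ is continuous up to $\sigma=1$ and that $z^{-1/2}|w-w(t,1)|$ is bounded. It also shows that $A(t):=w(t,1)$ satisfies
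\begin{equation}\label{eA}
\dot A=\frac{q_\N-k^2}{1-k^2}\,A .
\end{equation}

As long as $\|w\|\le M$, we have $\mu\lesssim k^2\sigma^2$. By \eqref{e1}, $\lambda$ then stays bounded away from zero on bounded $t$-intervals, and by (F2) the solution continues. So $\|w\|\le M$ is the only bootstrap assumption that we need.

\section{The estimates for the unstable mode}\label{sec:mode}

Define
\[
v=w-w_k,\qquad y(t)=v(t,1),\qquad \omega(t)=\|z^{-\frac12}(v-y)\|,\qquad \T v=\frac1\sigma\int_0^\sigma\frac{s\,v(s)}{1-s}\dd s .
\]
Then $\dot y=\dot A$ and $\|v\|\le|y|+\omega$.

\begin{lemma}\label{lem:mass}
If $\|w\|\le M$, then
\begin{align}
q_\N-k^2&=2k^2\int_0^1v\log\frac1z\dd\sigma+k^2\int_0^1(\T v)^2\dd\sigma+O(k^4\|v\|)\label{q1}\\
&=k^2y(2+y)+O(k^2\omega+k^4|y|).\label{q2}
\end{align}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:coef} and \ref{lem:back},
\[
q_\N-k^2=\int_0^1(\theta^2-\theta_k^2)\dd\sigma+O(k^4\|v\|).
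\]
Since $|z^\gamma-1|\le\gamma L$, formula \eqref{wdef} gives
\[
\theta-\theta_k=k\T v+O(k^3\|v\|L^2),\qquad \theta_k=k\T1+O(k^3L^2).
\]
A direct computation shows that
\[
\T1=\frac1\sigma\log\frac1z-1,\qquad \int_s^1\frac{\T1}{\sigma}\dd\sigma=\frac{1-s}{s}\log\frac1{1-s}.
\]
By Fubini's theorem, $\int_0^1\T1\cdot\T v\dd\sigma=\int_0^1v\log\frac1z\dd\sigma$. This proves \eqref{q1}. Taking $v=1$ in the last identity gives $\int_0^1(\T1)^2\dd\sigma=1$. Now \eqref{q2} follows by writing $v=y+(v-y)$.
\end{proof}

\begin{lemma}\label{lem:osc}
If $\|w\|\le M$ on $[t_0,t]$, then
\begin{equation}\label{osc}
\omega(t)\le\bar\omega(t):=e^{-\frac14(t-t_0)}\omega(t_0)+Ck^2\int_{t_0}^te^{-\frac14(t-t')}|y(t')|\dd t' .
\end{equation}
The same estimate holds with $\omega$ and $y$ replaced by $\|z^{-1/2}(w-A)\|$ and $A$.
\end{lemma}

\begin{proof}
Subtracting the equation for $w_k$ from \eqref{ew} gives
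\begin{equation}\label{ev}
\partial_tv-zVv'=G:=av+(a-a_k)w_k+(f-f_k)+z(V-V_k)w_k' .
\end{equation}
We apply Lemma \ref{lem:coef} with $\rho=\|v\|$, together with Lemma \ref{lem:back}. This yields $\dot y=G(1)$ and
\begin{equation}\label{G}
|G-G(1)|\lesssim k^2z^{\frac12}(|y|+\omega).
\end{equation}
For instance, $av-a(1)y=a(v-y)+(a-a(1))y$, and the second term of $G$ is split in the same way. Along a characteristic,
\[
\frac{\mathrm{d}}{\mathrm{d}t}\big[z^{-\frac12}(v-y)\big]=-\frac V2\,z^{-\frac12}(v-y)+z^{-\frac12}\big(G-G(1)\big).
\]
Since $V\ge\frac23$, integration gives
\[
\omega(t)\le e^{-\frac13(t-t_0)}\omega(t_0)+Ck^2\int_{t_0}^te^{-\frac13(t-t')}(|y|+\omega)\dd t' .
\]
For $Ck^2\le\frac1{12}$, Gronwall's inequality gives \eqref{osc}. For the last assertion, repeat the argument with the zero solution in place of $w_k$.
\end{proof}

By \eqref{eA} and \eqref{q2},
\begin{equation}\label{ydot}
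|\dot y|\lesssim k^2(|y|+\omega).
\end{equation}
Hence, while $y\ne0$, the ratio $\tau=\bar\omega/|y|$ satisfies
\begin{equation}\label{tau}
\dot\tau\le-\tfrac14\tau+Ck^2(1+\tau)^2 .
\end{equation}
While $\tau$ is bounded, \eqref{ydot} prevents $y$ from vanishing.

\begin{proposition}\label{prop:dich}
There is an absolute constant $c>0$ with the following property. Suppose that at some time $t_0$,
\[
0<A\le A_*+1,\qquad y\ne0,\qquad \omega\le c|y| .
\]
\begin{enumerate}
\item If $y(t_0)>0$, the solution exists with $\|w\|\le M$ up to a finite time $t_1$ at which $w\ge A_*$ on $[0,1]$.
\item If $y(t_0)<0$, it exists with $\|w\|\le M$ for all $t\ge t_0$, and $\|w(t)\|\to0$ exponentially.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $c\le(A_*+2)^{-1}$, and consider times at which $A\le A_*+2$ and $\|w\|\le M$. For small $k$, the right side of \eqref{tau} is negative at $\tau=c$. So the inequality $\omega\le c|y|$ persists, and $y$ keeps its sign. In particular $\omega\le1$ and
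\[
|w-A|\le1+O(k^2).
\]
This improves the bootstrap assumption $\|w\|\le M$.

By \eqref{eA}, $A$ stays positive, so $y\ge-1-O(k^2)$. If $c$ and $k$ are small, \eqref{q2} gives
\begin{equation}\label{sign}
\frac{q_\N-k^2}{y}=k^2\big(2+y+O(c+k^2)\big)\ge\frac{k^2}{2}.
\end{equation}
Hence $\dot y/y\ge\frac12k^2A$, and $|y|$ increases.

If $y>0$, then $A\ge A(t_0)$ and $y$ grows at least exponentially. So $A$ reaches $A_*+2$ at a finite time $t_1$, and there $w\ge A_*$.

If $y<0$, then $\dot A/A\le-\frac12k^2|y(t_0)|$, so $A$ decays exponentially. The last assertion of Lemma \ref{lem:osc} then gives exponential decay of $\|w\|$.
\end{proof}

\begin{remark}
By \eqref{tau}, the ratio $\tau$ decays exponentially to $O(k^2)$. After that, $\dot y=\big(2k^2+O(k^4+k^2|y|)\big)y$. This is the growth rate stated in the abstract.
\end{remark}

A perturbation supported before $S_0$ has $y(0)=0$. We now show that it enters the cone $\omega\le c|y|$ after a bounded time.

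\begin{proposition}\label{prop:layer}
Let $F$ be as in Theorem \ref{main1}, let $k$ be small in terms of $F$, and let $0<|\epsilon|\le k^3$. Then the solution with data $\phi_k+\epsilon F$ satisfies the hypotheses of Proposition \ref{prop:dich} at a time $t_0$ depending only on $F$. Moreover $y(t_0)$ has the sign of $\epsilon$, and $|y(t_0)|\le C_Fk|\epsilon|$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $F$. Put $\beta=\epsilon/k$ and $F_2(\sigma)=(\sigma F)''$, so that $v(0,\sigma)=\beta z^{1-\gamma}F_2(\sigma)$. Choose $T$ such that $F=0$ for $z\le e^{-T}$. The function
\[
v^0(t,\sigma)=\beta\,ze^{-t}F_2(1-ze^{-t})
\]
solves $\partial_tv^0-z\partial_\sigma v^0=0$. It vanishes for $z\le e^{-T}$, and it vanishes identically for $t\ge T$.

On $[0,T]$, the estimates \eqref{osc} and \eqref{ydot} give $|y|+\omega\lesssim|\beta|$, which closes the bootstrap. Since $y(0)=0$, they also give $|y|\lesssim k^2|\beta|$. By \eqref{ev} and \eqref{G},
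\[
(\partial_t-zV\partial_\sigma)(v-v^0-y)=G-G(1)+(V-1)z\partial_\sigma v^0=O\big(k^2|\beta|z^{\frac12}\big).
\]
The initial value of $v-v^0-y$ obeys the same bound. Integrating along characteristics, we get
\begin{equation}\label{free}
\|v-v^0\|\lesssim k^2|\beta|\quad\text{on }[0,T],\qquad \omega(T)\lesssim k^2|\beta| .
\end{equation}

Now use \eqref{eA} and \eqref{q1}, with $A=1+O(k^2)$ and $|\beta|\le k^2$. This gives
\[
y(T)=2k^2\int_0^T\!\!\int_0^1v^0\log\frac1z\dd\sigma\dd t+O(k^4|\beta|).
\]
We have $\int_0^Tv^0\dd t=\beta\int_\sigma^1F_2\dd s=-\beta(\sigma F)'$. An integration by parts in $\sigma$ therefore yields
\[
y(T)=2k^2\beta\big(I(F)+O(k^2)\big).
\]
So for small $k$, $y(T)$ has the sign of $\epsilon$. By \eqref{free}, $\omega(T)\le B|y(T)|$ for a constant $B\ge1$ depending only on $F$.

Restart \eqref{osc} at time $T$. If $k$ is small in terms of $B$, then \eqref{tau} gives $\tau\le B$ and
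\[
\tau(t)\le Be^{-\frac14(t-T)}+4Ck^2(1+B)^2 .
\]
Thus $\tau\le c$ at $t_0=T+4\log(2B/c)$. On $[T,t_0]$ we have $|\dot y|\lesssim k^2|y|$. So $y$ keeps its sign and its order of magnitude, and $\|w\|\le M$ holds throughout.
\end{proof}

\section{The estimates for convex data}

This section uses neither self-similarity nor smallness. Define
\[
Q=P-\theta^3,\qquad H=DQ-(1+2\theta^2)Q,\qquad K=\theta\xi-q .
\]
For a smooth solution, $Q/r$ and $H/r^2$ are continuous up to the center. We call smooth data on $C_o\cap\{r<1\}$ \emph{convex} if $Q/r>0$ and $H/r^2>0$ on $[0,1)$. This is a pointwise condition on the first three derivatives of $\phi(r)$.

\begin{lemma}\label{lem:convex}
For convex data, the following holds on every region $\{u\le u_1,\ \ub\le\ub_1\}$, $\ub_1<1$, on which the solution is regular and $\lambda>0$. We have $Q\ge2\theta\ge0$, and $\lambda^2Q/r$ is non-decreasing in $u$.
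\end{lemma}

\begin{proof}
The definitions and \eqref{e2}, \eqref{e3} give the outgoing equations
\begin{align}
D\theta&=(\theta^2-1)\theta+Q,\label{c1}\\
DK&=(\theta^2-q-1)K+\xi Q,\label{c2}\\
D(Q-2\theta)&=(2\theta^2-1)(Q-2\theta)+H+2\theta^3 .\label{c3}
\end{align}
From \eqref{eP} and \eqref{e2},
\begin{equation}\label{c4}
\Db Q=(2q-1)Q+3\theta K .
\end{equation}
We commute \eqref{c4} with $D$, using \eqref{comm}, \eqref{c1} and \eqref{c2}. The result is
\[
\Db DQ=(3q-2)DQ+\big[2(1+q)\theta^2+1-2q+6K\big]Q+3\theta K(2\theta^2-3).
\]
Subtracting $\Db[(1+2\theta^2)Q]$ gives
\begin{equation}\label{c5}
\Db H=(3q-2)H+(3q+10K)Q-12\theta K .
\end{equation}

Suppose that $Q,H\ge0$ on a cone $C_u$. We integrate from the center, in this order, equation \eqref{c1}, the equation for $D\xi$, equation \eqref{c2} and equation \eqref{c3}. Each is linear in its unknown with a non-negative source. We obtain
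\[
\theta\ge0,\qquad \xi\ge0,\qquad K\ge0,\qquad Q\ge2\theta .
\]
By \eqref{e1}, \eqref{c4} and \eqref{c5}, it follows that on this cone
\[
\Db\Big(\frac{\lambda^2Q}{r}\Big)=\frac{3\lambda^2\theta K}{r}\ge0,\qquad
\Db\Big(\frac{\lambda^3H}{r^2}\Big)\ge\frac{\lambda^3}{r^2}(3q+4K)Q\ge0 .
\]
So as long as these two quantities are positive, they stay above their initial minima on $[0,\ub_1]$. These minima are positive, and a continuity argument in $u$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:convex}
Suppose that the data are convex and that there is no trapped sphere in $\{\ub<1\}$. Then the solution is regular, with $\lambda>0$, on the whole triangle $\{0\le u\le\ub<1\}$.
\end{proposition}

\begin{proof}
If $\lambda$ vanished at some point, \eqref{rr} would make it negative immediately afterwards. So $\lambda>0$. Let $u_*$ be the supremum of those $u$ for which the center is regular. By (F2), the solution exists on $\{u<u_*,\ u\le\ub<1\}$. Suppose for contradiction that $u_*<1$.

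We first show that the cones $C_u$ keep a definite size as $u\to u_*$. Choose $u_*<\ub_0<\ub_1<\ub_2<1$ with equal spacing $d$. For $u<u_*$ put $R_2=r(u,\ub_2)$. By Lemma \ref{lem:convex}, $\lambda^2Q/r\ge2c_2$ for $\ub\le\ub_2$, where $c_2>0$ does not depend on $u$. By \eqref{c1} and $Q\ge2\theta$, we have $D\theta\ge\frac12Q+\theta^3$. Hence
\[
\partial_{\ub}\theta\ge\frac{c_2}{\lambda}+\frac{\lambda\theta^3}{R_2}\ge2\sqrt{\frac{c_2}{R_2}}\;\theta^{\frac32}.
\]
The first inequality on $[\ub_0,\ub_1]$ and the Cauchy--Schwarz inequality give $\theta(u,\ub_1)\ge c_2d^2/R_2$. The second, integrated over $[\ub_1,\ub_2]$, gives $\theta(u,\ub_1)\le R_2/(c_2d^2)$. Therefore $R_2\ge R_*:=c_2d^2$.

Next, \eqref{c1} also gives $D\theta\ge\theta+\theta^3$, that is,
\[
D\log\frac{\theta^2}{1+\theta^2}\ge2 .
\]
Integrating from $r$ to $R_2$ yields $\theta^2/(1+\theta^2)\le r^2/R_*^2$. For $r\le R_*/2$ we conclude that
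\[
\mu\le\frac1r\int_0^r\theta^2\dd r\le\frac{r^2}{R_*^2}.
\]
By \eqref{e1}, $\lambda\le1$, and so $r\le\ub-u$. Thus $\mu\to0$ as $(u,\ub)\to(u_*,u_*)$. By (F2) the solution extends across this point, which contradicts the choice of $u_*$.
\end{proof}

\begin{lemma}\label{lem:data}
For small $k$, the data $\kappa\phi_k$ with $0<\kappa\le2$ are convex. So are the data $\phi_k+\epsilon F$, for $F\in C_c^\infty((0,1))$ and $|\epsilon|$ small in terms of $k$ and $F$.
\end{lemma}

\begin{proof}
On $C_o$ we have $r=\sigma$. With $W=P/\sigma$,
\[
\frac Q\sigma=W-\frac{\theta^3}{\sigma},\qquad
\frac H{\sigma^2}=W'-\frac{5\theta^2W}{\sigma}+\frac{4\theta^3+2\theta^5}{\sigma^2}.
\]
For the data $\kappa\phi_k$, Lemma \ref{lem:back} gives
\[
W=\kappa kz^{\gamma-1}\big(1+O(k^2)\big),\qquad W'=\kappa kz^{\gamma-2}\big(1+O(k^2)\big),\qquad 0\le\theta\lesssim\kappa k\sigma L .
\]
In both expressions the negative term is $O(k^2)$ times the first term. This proves the first claim. Adding $\epsilon F$ changes the two expressions by $O(\epsilon)$, and only on a compact subset of $(0,1)$. This proves the second.
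\end{proof}

\section{The trapped surface formation}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
For the data $\phi_k+\epsilon F$, Proposition \ref{prop:layer} provides the hypotheses of Proposition \ref{prop:dich}, with $y$ of the sign of $\epsilon$. For the data $\kappa\phi_k$, Lemma \ref{lem:back} gives at $t=0$
\[
0<A\le3,\qquad y=(\kappa-1)w_k(1),\qquad \omega\lesssim k^2|y| .
\]
So the hypotheses hold at $t_0=0$, with $y$ of the sign of $\kappa-1$.

\emph{The case $y>0$.} At the time $t_1$ we have $A_*\le w\le M$ and $\mu\le\frac12$. Put $\zeta=e^{-1/\gamma}$. For $z\le\zeta$ and small $k$, formula \eqref{wdef} gives
\[
\theta\ge kA_*\int_0^{1-\zeta}s(1-s)^{\gamma-1}\dd s\ge kA_*\Big(\frac{1-e^{-1}}{\gamma}-1\Big)\ge\frac{kA_*}{2\gamma}.
\]
Since $k^2\ge\gamma/2$, this implies $\theta^2\ge A_*^2/(8\gamma)$.

Consider the spheres $z=\zeta$ and $z=\zeta/2$ on this cone. Both lie in $\{\ub<1\}$, and their relative separation satisfies $\delta\le\zeta\le\delta_1$. From $2\partial_rm=(1-\mu)\theta^2$ we obtain
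\[
\frac{2(m_2-m_1)}{r_2}\ge\frac12\cdot\frac{A_*^2}{8\gamma}\cdot\frac\zeta2=\frac{A_*^2}{32}\,\zeta\log\frac1\zeta>c_1\delta\log\frac1\delta .
\]
Suppose there were no trapped sphere in $\{\ub<1\}$. By Lemma \ref{lem:data} and Proposition \ref{prop:convex}, the solution would be regular with $\lambda>0$ on the whole triangle. This contradicts (F3), so collapse occurs.

The trapped sphere lies to the future of the cone $t=t_1$, so its radius is at most $e^{-t_1}$. On $[t_0,t_1]$ we have $\dot y\lesssim k^2y$, and $y(t_1)\ge1$. In Theorem \ref{main1}, $y(t_0)\to0$ as $\epsilon\searrow0$. Hence $t_1\to\infty$, and the radius tends to zero.

\emph{The case $y<0$.} The solution exists with $\lambda>0$ for all $t$, and $\|w(t)\|$ decays exponentially. By \eqref{wdef} and \eqref{ndef}, $\|\mu(t)\|$ and $q_\N(t)$ also decay exponentially. In particular the integral \eqref{blue}, which equals $\int_0^\infty q_\N\dd t$, is finite.

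The total variation of $\partial_r(r\phi)$ on $C_u\cap\{\ub\le1\}$ is
\[
\int_0^1kz^{\gamma-1}|w|\dd\sigma\le\frac k\gamma\|w(t)\|\longrightarrow0 .
\]
Fix a cone $C_u$ on which this is less than half of the constant in (F1). Along $C_u$, the function $\partial_r(r\phi)$ is continuous and of bounded variation across $\N$. So its variation on $C_u\cap\{\ub\le1+\eta\}$ is still below that constant for some $\eta>0$. By (F1), a BV solution exists on the whole domain of dependence of this segment. That domain contains a neighborhood of the vertex of $\N$, so regularization occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Fix $\epsilon>0$. The trapped sphere of Theorem \ref{main1} lies in $\{\ub<1\}$. Its causal past to the future of $C_o$ is therefore compact and lies in the region where the solution is smooth.

Keep the parameter $\ub$ and the lapse on $C_o$ as in this solution, and perturb the free data in the given shell. The solution does not change before the incoming cone through the inner boundary of the shell. We thus have a characteristic problem on two transversal null hypersurfaces with smooth data. By its well-posedness \cite{Ren} and Cauchy stability, a sufficiently small perturbation has a development that is $C^2$-close to the spherically symmetric one on a neighborhood of the trapped sphere. Both null expansions of that sphere then remain negative.

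For the last assertion, choose for each $\epsilon$ a non-symmetric perturbation of the conformal metric with non-zero shear. Take it small enough for the preceding argument to apply, and smaller than $\epsilon$ in $C^{\lceil1/\epsilon\rceil}$.
\end{proof}

\end{document}
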